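\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{\Large Spectral Radii of Products of Sparse Random Rectangular Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Take $m$ independent rectangular $0$--$1$ matrices whose product is square, each chosen uniformly among the matrices with given constant row and column sums. We keep $m$ and these sums fixed and let the dimensions grow. We prove that the largest modulus of the nontrivial eigenvalues of the product has a Gumbel limit, and that the outermost conjugate pairs have Poisson counts. The normalization is the one found by Qi and Xie for Gaussian factors, with an explicit change in one parameter. For $m=1$ this gives the limiting distribution of the second eigenvalue of a random $d$-regular directed graph for every fixed $d\ge2$. The results follow from a universality theorem for a deterministic sparse bistochastic matrix multiplied by a random permutation.
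\end{abstract}

\noindent\textbf{Keywords:} spectral radius, Gumbel distribution, universality, sparse random matrix, random regular digraph.

\noindent\textbf{AMS 2020 Subject Classification:} 60B20, 15B52, 60G70, 05C80.

\section{Introduction}\label{intro}

A central theme of random matrix theory is that limit laws computed for Gaussian matrices hold for matrices that are far from Gaussian. For the extreme eigenvalues of Hermitian matrices these are the laws of Tracy and Widom \cite{TW}. Huang, McKenzie and Yau \cite{HMY} prove that they hold even for random regular graphs of fixed degree.

For the spectral radius of a non-Hermitian matrix the corresponding law is Gumbel's. Rider \cite{Rider} obtains it for the complex Ginibre ensemble. Rider and Sinclair \cite{RS} treat the real ensemble, where the limit takes the form $\exp(-e^{-y}/2)$. Jiang and Qi \cite{JQ} and Gui and Qi \cite{GQ} study products of Ginibre matrices and truncated unitary matrices. Qi and Xie \cite{QX} consider products of complex Gaussian matrices of sizes $n_r\times n_{r+1}$. They find that the fluctuations depend on the dimensions only through $\sum_r1/n_r$, and are Gumbel when this sum tends to zero. Rates of convergence for square factors are given by Ma and Meng \cite{MM}.

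All these results start from an exact eigenvalue density. Without such a formula, Cipolloni, Erd\H{o}s and Xu \cite{CEX} prove the Gumbel law for a dense matrix with i.i.d.\ complex entries. For directed Erd\H{o}s--R\'enyi graphs whose mean degree grows like a power of the size $N$, He \cite{He} proves universality of the local edge statistics and locates the edge up to a relative error $N^{-1/2+o(1)}$.

Much less is known when each row has a bounded number of nonzero entries. Coste \cite{Coste} shows that the nontrivial eigenvalues of a random $d$-regular digraph have modulus at most $\sqrt d+o(1)$; see also Coste, Lambert and Zhu \cite{CLZ}. Bordenave, Qiu and Zhang \cite{BQZ} extend this bound to a sparse bistochastic matrix multiplied by a random permutation. The oriented Kesten--McKay law of He and Huang \cite{HH} implies that $\sqrt d$ is the true limit. Related recent results are due to Bordenave and Zhu \cite{BZ} and Coste and Zhu \cite{CZ}. To our knowledge, no limiting distribution for the spectral radius has been obtained in any of these models.

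This paper determines the limiting distribution at bounded degree. We treat the model of \cite{BQZ} when the rows and columns have equal Euclidean norms. From it we deduce the Gumbel law for products of sparse rectangular $0$--$1$ matrices and for random $d$-regular digraphs. The last result is the directed counterpart of \cite{HMY}.

Section~\ref{main} states the results and describes the method. Section~\ref{proofs} contains the lemmas and the proofs.

\section{Main Results}\label{main}

If all row and column sums of a square matrix equal the same number, that number is an eigenvalue. We remove one copy of it and call the remaining eigenvalues {\it nontrivial}. For small $\Delta>0$ we use the constants of \cite{QX},
\[
\alpha(\Delta)=2\Delta^{-1/2}(-\ln\Delta)^{1/2},\qquad
\beta(\Delta)=-\ln\Delta-\ln(-\ln\Delta)-\ln\sqrt{2\pi}.
\]
Fix an integer $d\ge2$ and $\rho\in(0,1)$. Let $Q=Q_N$ be deterministic $N\times N$ matrices satisfying the following condition.

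\medskip
\noindent{\bf (A)} $Q$ is bistochastic, with at most $d$ nonzero entries in each row and column. Apart from at most $\ln N$ {\it exceptional} ones, all rows and columns have Euclidean norm $\rho$.
\medskip

\noindent Set
\[
\Delta_N=N^{-2}\tr\big(\rho^{-2}QQ^T-I\big)^2 .
\]
We begin with the general result.

\begin{theorem}\label{t1}
Assume {\rm(A)}. Let $\Pi$ be a uniform $N\times N$ permutation matrix and let $\lambda_j$ be the nontrivial eigenvalues of $Q\Pi$. For every $y\in\mathbb R$, as $N\to\infty$,
\[
\#\big\{j:\ \alpha(\Delta_N)(\rho^{-1}|\lambda_j|-1)-\beta(\Delta_N)>y\big\}\ \xrightarrow{d}\ 2Z_y,
\]
where $Z_y$ is a Poisson variable with mean $e^{-y}/2$. In particular,
\[
\lim_{N\to\infty}\PP\Big(\alpha(\Delta_N)\big(\rho^{-1}\max_j|\lambda_j|-1\big)-\beta(\Delta_N)\le y\Big)=\exp\big(-\tfrac12e^{-y}\big).
\]
\end{theorem}

We next turn to products. Fix $m\ge1$ and integers $d_r,d_r'\ge2$ for $1\le r\le m$. Let $n=n_1=n_{m+1}$ and $n_2,\dots,n_m$ satisfy $n_rd_r=n_{r+1}d'_r$. Let $A_1,\dots,A_m$ be independent, with $A_r$ uniform among the $n_r\times n_{r+1}$ matrices having entries in $\{0,1\}$, row sums $d_r$ and column sums $d'_r$. Put
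\begin{equation}\label{Dn}
\widehat\Delta_n=\sum_{r=1}^m\frac1{n_r}\Big(1-\frac1{d_r}\Big).
\end{equation}

\begin{theorem}\label{t2}
As $n\to\infty$, both conclusions of Theorem~\ref{t1} hold for the nontrivial eigenvalues of $A_1\cdots A_m$, with $\rho$ replaced by $(d_1\cdots d_m)^{1/2}$ and $\Delta_N$ by $\widehat\Delta_n$.
\end{theorem}

\noindent{\bf Remark 1.} Sparsity enters only through the factors $1-1/d_r$ in \eqref{Dn}. Without them, $\widehat\Delta_n$ is the parameter of \cite{QX}. The factor $1/2$ in the limit comes from complex conjugation, as in \cite{RS}. Since $m$ is fixed, $\widehat\Delta_n\to0$. The two other regimes of \cite{QX} are not considered here.

\noindent{\bf Remark 2.} Theorem~\ref{t1} also covers $\sum_ip_i\Pi_i$, where the $\Pi_i$ are independent uniform permutation matrices and $(p_1,\dots,p_d)$ is a positive probability vector. Indeed, the law of this matrix is unchanged on multiplication by $\Pi$. Here $\rho^2=\sum p_i^2$ and $N\Delta_N=1-\rho^{-4}\sum p_i^4+O_p(1/N)$.

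\begin{coro}\label{cor}
Fix $d\ge2$. Let $\lambda$ be a nontrivial adjacency eigenvalue of largest modulus of a uniform $d$-regular digraph on $n$ vertices, without loops or multiple edges. Put $\Delta=(d-1)/(dn)$. Then $\alpha(\Delta)(d^{-1/2}|\lambda|-1)-\beta(\Delta)$ converges weakly to the distribution function $\exp(-e^{-y}/2)$.
\end{coro}

\noindent{\bf Strategy for the proofs.} As in \cite{BCG}, we study the zeros of the reciprocal characteristic polynomial. We reveal $\Pi$ one entry at a time and eliminate the corresponding row and column. This produces a Markov chain of shrinking matrices, which we follow until their size is $N^{1/2+\varepsilon}$. Two traces are almost conserved along the chain. One encodes the distance to the edge and the other encodes $\Delta_N$ (Lemma~\ref{lboot}). At the end the matrix is close to one of very small rank (Lemma~\ref{ltheta}). The unrevealed part of $\Pi$ therefore acts through a small number of linear statistics. These can be replaced by Gaussian variables with a small {\it relative} error in probability (Lemmas~\ref{lremove} and \ref{ltransfer}). The zeros of the Gaussian determinant are then counted by the Kac--Rice formula (Lemma~\ref{lKR}).

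Several tools come from elsewhere. The treatment of short cycles follows the tangle-free method of \cite{Bor,BQZ}. Lemma~\ref{ltheta} uses a discrete form of the method of characteristics \cite{HL,SW}; see also \cite{HK} for a flow approach to sparse graphs. Formula \eqref{dual} is a duality of the type studied in \cite{FK}. For Kac--Rice methods for non-Hermitian matrices, see \cite{Fy}.

\section{Proofs}\label{proofs}

We assume (A), take $N$ large, and write $\Delta=\Delta_N$ and $T=Q/\rho$. Positive constants $c,C,c_1,\dots$ depend only on $d$ and $\rho$, while $C_q$ may also depend on $q$. We use an integer $p\ge2$ and exponents $\delta\gg\varepsilon\gg\kappa>0$, chosen in the following order. First $\delta$ is small in terms of $d,\rho$. Next $p$ is arbitrary. Then $\varepsilon$ is small in terms of $\delta,p$, and $\kappa$ is small in terms of $\varepsilon$.

We write $X\prec Y$ if $|X|\le N^{C\kappa}Y$. An event holds {\it with very high probability} (w.v.h.p.) if it fails with probability $O(N^{-j})$ for every $j$. The Euclidean, operator and Hilbert--Schmidt norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_2$. In every dimension $K$ we set $J=\one\one^T/K$.

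A nonexceptional row of $TT^T$ has sum $\rho^{-2}$, diagonal entry $1$ and at most $d^2$ nonzero entries. Hence $\Delta\asymp1/N$. In a nonexceptional row or column of $Q$, the entries other than the largest sum to at least $1-\rho$. So the entries in such rows and columns of $T$ are bounded by a constant $\tau\in[d^{-1/2},1)$. The nonzero nontrivial eigenvalues of $Q\Pi$ are the numbers $\rho/z$, where $z$ runs through the zeros of
\[
f(z)=\det\big(I-z\rho^{-1}(Q-J)\Pi\big).
\]

\subsection{Some Preliminary Lemmas}

Call a row $a$ and a column $b$ a {\it pair} if $\Pi_{ba}=1$. We reveal the pairs in uniformly random order. {\it Time} $K$ is the moment when $K$ pairs remain, so time runs downwards from $N$. The rows and columns of the remaining pairs are {\it free}, and $\Pi_K$ is the corresponding submatrix of $\Pi$. Given the past, the next pair $(a,b)$ is uniform among the $K^2$ choices of a free row and a free column. In one-step computations $\E$ is the average over this choice, and a prime refers to time $K-1$.

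Define matrices $M=M_z$, indexed by the free rows and columns, by $M_z=J+z\rho^{-1}(Q-J)$ at time $N$ and
\begin{equation}\label{rec}
M'_{xy}=M_{xy}+\varphi_zM_{xb}M_{ay},\qquad \varphi_z=(1-M_{ab})^{-1}.
\end{equation}
For two parameters $z,w$ put
\[
B=M_zM_w^*-I,\qquad \tilde B=M_w^*M_z-I,\qquad L_z=I+\varphi_z(M_ze_b-e_a)e_a^T.
\]

\begin{lemma}\label{lalg}
Suppose that no pivot $M_{ab}$ equals $1$.

\noindent{\rm(1)} All row and column sums of $M$ equal $1$. The functions $f_K=\det(I-(M-J)\Pi_K)$ satisfy $f_K/K=\pm(1-M_{ab})f_{K-1}/(K-1)$.

\noindent{\rm(2)} After padding with zeros, $M'_z$ is $L_zM_z$ with column $b$ deleted, $B'=L_zBL_w^*$, and
\begin{equation}\label{LL}
L_w^*L_z=I+\varphi_zM_ze_be_a^T+\bar\varphi_we_ae_b^TM_w^*+\varphi_z\bar\varphi_w\tilde B_{bb}\,e_ae_a^T.
\end{equation}
\end{lemma}

\pf Summing \eqref{rec} gives the first claim. Thus $\Pi_K^T-M$ has zero row and column sums. All its cofactors are therefore equal, and $f_K=\pm\det(\Pi_K^T-M+J)$ is $\pm K$ times their value. Its Schur complement at $(a,b)$ is $\Pi_{K-1}^T-M'$, which proves (1). The formula for $M'_z$ restates \eqref{rec}. The formula for $B'$ follows from $L_zM_ze_b=L_ze_a$ and $L_ze_x=e_x$ for $x\ne a$. Multiplying out gives \eqref{LL}.\done

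Let $\sigma_K$ be deterministic. Increments $\xi_K$, which may be scalars or matrices with at most $2N$ rows and columns, form a {\it noise of size} $\sigma_K$ if
\[
\|\E\xi_K\|\prec\sigma_K/K,\qquad \|\E\xi_K\xi_K^*\|+\|\E\xi_K^*\xi_K\|\prec\sigma_K^2/K,\qquad\|\xi_K\|\prec\sigma_K .
\]
For scalars it suffices that $\E|\xi_K|\prec\sigma_K/K$ and $\xi_K\prec\sigma_K$.

\begin{lemma}\label{lnoise}
If $\xi_K$ is a noise of size $\sigma_K$ and the numbers $a_K$ are deterministic, then w.v.h.p.\ all partial sums of $\sum a_K\xi_K$ have norm $\prec\max_K|a_K|\sigma_K$.
\end{lemma}

\pf The conditional means are handled by $\sum1/K\prec1$. For the centered sum we use Freedman's inequality in the form of Tropp \cite[Corollary 1.3]{Tropp}. If an $r_1\times r_2$ matrix martingale starts at zero, has increments of norm at most $R$, and has both predictable quadratic variations of norm at most $v$, then its norm ever exceeds $u$ with probability at most $(r_1+r_2)\exp(-u^2/(2v+2Ru/3))$.\done

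Put
\[
K_0=\lceil N^{1/2+\varepsilon}\rceil,\qquad \ell=\lfloor\ln N/(100\ln d)\rfloor,\qquad\mu=\tau^{\ell/2},
\]
so that $N^{-1/400}\le\mu\le N^{-c}$. A {\it walk} of length $k$ from row $x_1$ to column $y_k$ is a sequence $x_1,y_1,\dots,x_k,y_k$ in which every $(x_{i+1},y_i)$ is a pair and whose weight $\prod_iT_{x_iy_i}$ is positive. For free $x,y$, let $P_{xy}(z)$ be the sum of $z^k\times$weight over the walks from $x$ to $y$ that have length $k\le\ell$ and use only revealed pairs. Put $W_{xy}=P_{xy}(1)$ and $\varpi_K=K^{-2}\sum_{x,y}W_{xy}^4$.

\begin{lemma}\label{llocal}
With probability $1-o(1)$ the following hold.

\noindent{\rm(1)} For each pair $(a,b)$, at most one walk of length at most $\ell$ leads from $a$ to $b$ without using that pair. If it has length $k$, its weight is at most $\tau^k$.

\noindent{\rm(2)} For $k\le\ell$, the total weights $W^{(k)}_{xy}$ of all walks of length $k$ from $x$ to $y$ are at most $C\tau^k$. Their squares have row and column sums at most $C$.

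\noindent{\rm(3)} $\sum_{K\ge K_0}\varpi_K\le\sqrt{\ln N}$.

\noindent{\rm(4)} At time $K_0$, each column of $W$ has at most one nonzero entry. For each $k\le\ell$, at most $d^kN^{3\varepsilon}$ free $(x,y)$ are joined by a walk of length at most $k$.
\end{lemma}

\pf Explore the walks of length at most $\ell$ from a root row, exposing the partner of each column reached. This takes $O(N^{0.01})$ exposures. Call an exposure a collision if the exposed row is exceptional or shares a column with a row reached earlier. Each exposure is a collision with conditional probability $O(N^{-0.99})$. Hence, with probability $1-o(1)$, no root has two collisions, no exceptional root has one, and at most $N^{0.03}$ roots have one.

The root and the rows exposed without collision have disjoint supports. So a walk from the root that avoids the colliding pair is determined by its endpoint. If the walk in (1) exists, then $(a,b)$ is the collision for the root $a$, and (1) follows.

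A walk that uses the colliding pair consists of the unique walk leading to it, some repetitions of the loop in (1), and a final piece determined by its first and last columns. Hence at most $d+1$ walks of a given length join $x$ to $y$. Each visits an exceptional row at most once. In the other rows the numbers $T_{xy}^2$ sum to $1$. This proves (2) for rows, and transposition gives the claim for columns.

By (2) and Minkowski's inequality, the rows and columns of $\sum_kW^{(k)}$ have bounded $\ell^4$ norms. Given $\Pi$, the pairs remaining at time $K$ form a uniform $K$-subset, so $j$ given pairs all remain with probability at most $(K/N)^j$. At most $N^{0.03}$ pairs have their own row and column joined by a short walk. Thus $\varpi_K$ has conditional mean at most $C/N+CN^{0.03}/K^2$, and (3) follows from Markov's inequality.

With probability $1-o(1)$ none of those $N^{0.03}$ pairs remains at time $K_0$. Apart from them, the expected number of columns violating (4) is $O(Nd^{2\ell}(K_0/N)^3)=o(1)$. The expected number of free $(x,y)$ joined in at most $k$ steps is $O(d^kN^{2\varepsilon})$. This proves (4).\done

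Let $\mathbb A_K=\{z:\ \big||z|-1\big|\le N^{-1/2}\ln^4N+K/N^2\}$. For $z,w\in\mathbb A_K$ and $K\ge K_0$ put
\[
D=D_{zw}=N\Big(\frac1{z\bar w}-1\Big),\qquad s_K=\frac K{K+D},\qquad \fm_K=-\frac{KD}{K+D}.
\]
Since $|K+D|\ge N/|zw|-(N-K)\ge K/2$, we have
\begin{equation}\label{ode}
|s_K|\asymp\frac K{K+|D|},\qquad\frac{s_{K-1}}{s_K}=1+\frac{\fm_K+O(1)}{K^2},\qquad \fm_{K-1}=\fm_K+\frac{\fm_K^2}{K^2}+O(1/K).
\end{equation}

\begin{lemma}\label{lboot}
With probability $1-o(1)$, for all $K\ge K_0$ and $z,w\in\mathbb A_K$,
\begin{gather}
|M_{xy}-P_{xy}|\le\mu,\label{H1}\\
|M^*e_x|^2\le N^\kappa,\qquad|Me_y|^2\le N^\kappa,\label{H2}\\
\sum_x(|M^*e_x|^2-1)^2+\sum_y(|Me_y|^2-1)^2\le N^{1-2c_1},\label{H3}\\
|\tr B-\fm_K|\le N^{1/2-\varepsilon/3}+N^{\varepsilon/10}|D|^{1/2},\label{H4}\\
\|B\|_2^2\le C_1(N|s_K|^2+K)+N^{1-c_1}.\label{H5}
\end{gather}
Moreover, all pivots have modulus at most $\tau_1=(1+\tau)/2$, and $\|B\|_2^2=N^2\Delta(1+O(N^{-\varepsilon/3}))$ when $z=w$.
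\end{lemma}

\pf Stop the chain when one of \eqref{H1}--\eqref{H5} first fails, or when the revealed pairs first violate (1)--(3) of Lemma~\ref{llocal}. We show for fixed $z,w$ that, w.v.h.p.\ on the event of that lemma, the five bounds hold with half their right sides up to and including the stopping time. By Cauchy's estimate $M'$ is $N^C$-Lipschitz on $\mathbb A_{K-1}$. A union bound over a fine net then proves the lemma.

Before stopping, the rows and columns of $W$ have $\ell^2$ norms $O(\ell)$, and those of $W$ and $M$ have bounded $\ell^4$ norms. Also
\[
\|M\|_2^2\le2K,\qquad\|B\|_2+\|M\|^2\le C\sqrt N,\qquad|Be_x|+|B^*e_x|\prec N^{1/4},
\]
and $B\one=B^*\one=0$. Call $(a,b)$ admissible if $P_{ab}$ is zero or a monomial $uz^k$ with $u\le\tau^k$. Then $|M_{ab}|\le\tau_1$.

Only admissible pairs occur on the event of Lemma~\ref{llocal}, so we are free to redefine the increments at other pairs. In Step 1 we set them to zero. Afterwards we set $\varphi_z=0$ whenever $|(M_z)_{ab}|>\tau_1$. We write $\varphi$ for any factor of the form $1+O(|(M_z)_{ab}|+|(M_w)_{ab}|)$. Since $\E|\varphi-1|^2\le C/K$, the Cauchy--Schwarz inequality gives, for any matrix $A$ known at time $K$:
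\begin{equation}\label{rule}
\varphi A_{ab}-K^{-2}\one^TA\one\ \text{ is a noise of size }\sigma_K\ \text{ if }\ K^{-1/2}\|A\|_2+\max|A_{xy}|\prec\sigma_K.
\end{equation}

In Steps 1 and 2, $q$ is a large even integer. We use the following consequence of the maximal inequality for nonnegative supermartingales. If $Z\ge0$ is at most $N^3u^q$ at time $N$ and
\begin{equation}\label{super}
\E Z'\le(1+1/K+C_q\varpi_K)Z+N^3u^q,
\end{equation}
then $Z\le N^{5+j}u^q$ at all times with probability at least $1-N^{-j}$.

{\it Step 1.} Let $\Xi=M-P$, $\xi_{xy}=\Xi'_{xy}-\Xi_{xy}$ and $Z=\sum|\Xi_{xy}|^q$. The polynomial $P'_{xy}-P_{xy}$ is the part of degree at most $\ell$ of $P_{xb}P_{ay}/(1-P_{ab})$. The $k$th coefficient of this series is at most $Ck^2\tau^k$. Hence
\[
|\xi_{xy}|\le C\big(|M_{xb}\Xi_{ay}|+|\Xi_{xb}|W_{ay}+W_{xb}W_{ay}|\Xi_{ab}|+\ell^2\tau^\ell\big),
\]
and therefore
\[
\sum_{x,y}\E|\xi_{xy}|^q\le C_q(\varpi_K+\mu^q+K^{-2})Z+C_qN^2(\ell^2\tau^\ell)^q.
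\]
Also $|\xi_{xy}|\le C|M_{xb}M_{ay}|+CW_{xb}W_{ay}$, so $\E|\xi_{xy}|^2\prec K^{-2}$. For the mean, $\E M_{xb}M_{ay}=K^{-2}$ and $\E W_{xb}W_{ay}\le CN^{0.02}K^{-2}$, and a proportion $O(N^{0.01}/K)$ of the pairs is inadmissible. By the Cauchy--Schwarz inequality, $|\E\xi_{xy}|\le N^{-1/5}/K$.

Expand $|\Xi_{xy}+\xi_{xy}|^q$ to first order, with remainder at most $C_q(|\Xi_{xy}|^{q-2}|\xi_{xy}|^2+|\xi_{xy}|^q)$. Young's inequality then gives \eqref{super} with $u=\ell^2\tau^\ell$. Initially $\Xi_{xy}=O(1/N)$. Taking $q$ large improves \eqref{H1}.

{\it Step 2.} In this step and the next, $z=w$. We treat rows; columns are symmetric. By Lemma~\ref{lalg}, $B'_{xx}=B_{xx}+\xi_x$ for $x\neq a$, where
\[
\xi_x=2\re(\varphi M_{xb}B_{ax})+\varphi|M_{xb}|^2B_{aa}.
\]
Since $\sum_aB_{ax}=0$, $\tr B\prec\sqrt N$ and $\sum_aB_{aa}^2\le CN^\kappa K$,
\[
\E\xi_x\prec N^{1/4}K^{-3/2}+\sqrt NK^{-2}\prec N^{-\varepsilon/2}/K,\qquad\E\xi_x^2\le CN^\kappa/K.
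\]
Let $u_x=2+B_{xx}\ge1$ and $Z=\sum u_x^q$. From $|B_{ax}|^q\le|B_{ax}|^2(u_a^{q-2}+u_x^{q-2})$ we get
\[
\sum_x\E\xi_x^q\le C_q\big(K^{-2}\max_x|Be_x|^2+\varpi_K+\mu^q\big)Z.
\]
The expansion used in Step 1 now gives \eqref{super} with $u=N^{\kappa/2}$. This improves \eqref{H2}.

{\it Step 3.} Let $B_0$ be the diagonal part of $B$ and $Y=\|B_0\|_2^2$. Then
\[
Y'-Y\le4\re\varphi(BB_0M)_{ab}+2\varphi B_{aa}(M^*B_0M)_{bb}+C\sum_x|M_{xb}B_{ax}|^2+CB_{aa}^2.
\]
The sum over $x$ is $\prec1$ and has mean $\prec N/K^2$. By \eqref{rule}, the right side is $CY/K$ plus a noise of size $\sqrt N$. Initially $Y\prec1$, so Lemma~\ref{lnoise} gives $Y\prec(N/K)^C\sqrt N$. Step 2 gives $Y\prec K$. Together these yield $Y\prec N^{1-3c_1}$ for a suitable $c_1\le1/10$, which improves \eqref{H3}.

{\it Step 4.} For general $z,w$, \eqref{LL} gives
\[
\tr B'-\tr B=\varphi(BM_z)_{ab}+\varphi(M_w^*B)_{ba}+\varphi B_{aa}\tilde B_{bb}.
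\]
The matrices in the first two terms have entries $\prec N^{1/4}$ and Hilbert--Schmidt norm $O(N^{3/4})$. These terms are noises of size $N^{1/2-\varepsilon/2}$. Applying \eqref{H4} to $(z,z)$, $(w,w)$ and $(z,w)$ gives $\|M_z-M_w\|_2^2\prec\sqrt N+|D|$. With \eqref{H3} this gives $\sum|B_{xx}|^2\prec N^{1-2c_1}+|D|$. So the last term is $(\tr B)^2/K^2$ plus a noise of size $N^{1/2-c_1}+|D|^{1/2}$.

By \eqref{ode} and \eqref{H4}, the error $\mathcal E=\tr B-\fm_K$ therefore satisfies $\mathcal E'=(s_{K-1}/s_K)^2\mathcal E+\xi_K$, where $\xi_K$ is a noise of size $N^{1/2-\varepsilon/2}+|D|^{1/2}$. Initially $\mathcal E=O(\ln N)$, and $|s_K/s_j|\le C$ for $j\ge K$. Lemma~\ref{lnoise} improves \eqref{H4}.

{\it Step 5.} Let $S=\|B\|_2^2$, let $\bar S_K$ be the right side of \eqref{H5}, and let $\Theta_z=L_z^*L_z-I$. Then
\[
S'-S=\tr(\Theta_zBB^*)+\tr(\Theta_wB^*B)+\tr(B^*\Theta_zB\Theta_w).
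\]
The first trace is $2\re\varphi(BB^*M_z)_{ab}+\varphi(|M_ze_b|^2-1)(BB^*)_{aa}$. Here $\|BB^*M_z\|_2\le CSN^{1/4}$, the entries of this matrix are $\prec N^{3/4}$, and $(BB^*)_{aa}\prec\sqrt N$. By \eqref{rule} this trace is a noise of size
\[
\sigma_K=N^{-\varepsilon/2}\bar S_K+N^{1-2c_1}.
\]
The same holds for the second trace. The third is $2\re\varphi\bar B_{aa}(M_z^*BM_w)_{bb}$, up to an error
\[
\prec|(BM_w)_{ab}|^2+|(M_z^*B)_{ba}|^2+(|M_ze_b|^2-1)^2+(|M_we_b|^2-1)^2.
\]
This error is $\prec\sqrt N$ and has mean $\prec S\sqrt N/K^2+N^{1-2c_1}/K$, so it is a noise of size $\sigma_K$.

The diagonal entries of $M_z^*BM_w$ are $\prec\sqrt N$ and sum to $S+\tr B$. By the polar decomposition of $B$, their moduli sum to at most $\|B\|_2(\|M_zM_z^*\|_2+\|M_wM_w^*\|_2)\le CN$. Thus \eqref{rule}, \eqref{ode} and \eqref{H4} give
\[
S'=|s_{K-1}/s_K|^2S+O(|\fm_K|^2/K^2)+\text{noise of size }\sigma_K.
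\]
Since $|\fm_j/s_j|=|D|$, the middle terms contribute $O(|s_KD|^2/K)=O(\min(K,|D|))$ in total. By \eqref{ode}, $|s_K/s_j|^2\sigma_j\le C\sigma_K$ for $j\ge K$, so the noise contributes $\prec\sigma_K$. Initially $S\le CN$, and $S=N^2\Delta+O(N^{2/3})$ if $z=w$. This improves \eqref{H5} when $C_1$ is large, and proves the last assertion.\done

The next lemma shows that at time $K_0$ almost all of $\|M\|_2^2$ is carried by few singular values, none of which dominates. Put $h=N^{1/2-6\delta}$.

\begin{lemma}\label{ltheta}
With probability $1-o(1)$, at time $K_0$ and for all $z\in\mathbb A_{K_0}$,
\[
\|M\|^2\le CN^{1/2-\varepsilon/6},\qquad\tr\min(MM^*,h)\le CN^{1/2-2\delta+2\varepsilon}.
\]
\end{lemma}

\pf We keep the stopping time and the conventions of the last proof, and fix $z=w$ in a fine net. For $N^{-1/2}\le\theta\le1/h$ set $\cG=(I+\theta B)^{-1}$ and $g(\theta)=\tr B\cG$. Put
\[
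u=(B\cG M)_{ab},\qquad v=(B\cG)_{aa},\qquad\tilde v=(\tilde B(I+\theta\tilde B)^{-1})_{bb}.
\]
Computing a $2\times2$ determinant from \eqref{LL} gives
\[
\frac{\det(I+\theta B')}{\det(I+\theta B)}=\det(I+\theta B\cG\Theta_z)=|1+\varphi_z\theta u|^2+|\varphi_z|^2\theta(1-\theta)v\tilde v.
\]
Let $u_1=\partial_\theta(\theta u)=(B\cG^2M)_{ab}$, and define $v_1,\tilde v_1$ in the same way. By \eqref{H2} and $\|M^*\cG\|\le C\theta^{-1/2}$, we have $u,u_1\prec\theta^{-1/2}$ and $v,v_1,\tilde v,\tilde v_1\prec1$. Taking the logarithmic derivative in $\theta$, we obtain
\[
g'(\theta)-g(\theta)=2\re\varphi u_1+\varphi(v_1\tilde v+v\tilde v_1-v\tilde v)+\xi,
\]
where the prime still denotes time $K-1$, and $\xi\prec\theta(|u|^2+|u_1|^2+v^2+v_1^2+\tilde v^2+\tilde v_1^2)$.

The matrices defining $u$ and $u_1$ have Hilbert--Schmidt norm at most $C\sqrt K/\theta$. Also $|v-B_{aa}|+|v_1-B_{aa}|\le C\theta(B^2)_{aa}$, so $\sum_a(v^2+v_1^2)\prec N^{1-2c_1}+\theta N\prec\theta^{-2}$. The same holds for $\tilde v,\tilde v_1$. By \eqref{rule},
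\begin{equation}\label{burgers}
g'-g=K^{-2}(g^2+2g\,\theta\partial_\theta g)+\text{noise of size }1/\theta.
\end{equation}

Let $\theta_N$ be $N^{-1/2+\varepsilon/4}$ or $N^{-1/2+2\delta}$. In the definitions of $s_K$ and $\fm_K$, now take for $D$ the solution of $\fm_N=g(\theta_N)$ at time $N$. Since $\|B\|\le C$ at that time,
\[
D=D_{zz}+\theta_NN^2\Delta+O(N^{1/4})>0.
\]
We follow the characteristic $\theta_K=\theta_N(s_N/s_K)^2$. We have $|\theta\partial_\theta g|+|\theta^2\partial_\theta^2g|\le CK$. Since $B'-B$ has rank at most two, interlacing gives $\theta\partial_\theta(g'-g)=O(1/\theta)$. Hence \eqref{ode} and \eqref{burgers} show that $\mathcal E=g(\theta_K)-\fm_K$ satisfies
\[
\mathcal E'=\big((s_{K-1}/s_K)^2+2K^{-2}\theta\partial_\theta g\big)\mathcal E+\text{noise of size }1/\theta_K,
\]
as long as $|\mathcal E|\le N^{\varepsilon/10}/\theta_K$.

Now $\partial_\theta g\le0$. So at each step $\mathcal E/s_K^2$ is multiplied by a number in $[0,1]$ and receives a noise of size $1/\theta_N$. By Abel summation it is at most twice the largest modulus of a partial sum of this noise. Thus $\mathcal E\prec1/\theta_K$ throughout, w.v.h.p.

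{\it Case 1:} $\theta_N=N^{-1/2+\varepsilon/4}$. At time $K_0$ we have $\theta=\theta_N(1+O(N^{-3\varepsilon/4}))$ and $\fm_K=-D+O(N^{1/2-\varepsilon/2})$. By Lemma~\ref{lboot},
\[
\theta^2\tr B^3\cG=g(\theta)-\tr B+\theta\tr B^2=O(N^{1/2-\varepsilon/12}).
\]
The negative eigenvalues of $B$ contribute $O(\theta^2K)=o(1)$. So the largest eigenvalue $\lambda$ of $B$ satisfies $\lambda\le1/\theta$ or $\theta\lambda^2\le CN^{1/2-\varepsilon/12}$. This proves the first bound.

{\it Case 2:} $\theta_N=N^{-1/2+2\delta}$. At time $K_0$ we have $s_K\asymp N^{\varepsilon-2\delta}$ and $\theta\asymp N^{-2\varepsilon}/h$. Therefore
\[
\tr\min(MM^*,h)\le2\tr MM^*\cG=2\big(K+(1-\theta)g(\theta)\big)\le CKs_K,
\]
which is the second bound.\done

We now remove the few large entries of $M$ and collect what is needed later.

\begin{lemma}\label{lred}
There are a $\sigma$-field $\mathcal F$, containing the pairs revealed by time $K_0$, and an event in $\mathcal F$ of probability $1-o(1)$ on which the following hold. Given $\mathcal F$, the unrevealed pairs form a uniform permutation matrix $\Pi_K$ of size $K\sim N^{1/2+\varepsilon}$. There is an $\mathcal F$-measurable $K\times K$ matrix $R_z$, analytic in $|z|\le1+N^{-1/2}\ln^4N$, with zero row and column sums and $R_{\bar z}=\bar R_z$. In that disc $f$ and $\det(I-R_z\Pi_K)$ have the same zeros, with multiplicities. For $z,w\in\mathbb A_0$:

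\noindent{\rm(1)} the entries of $R_z$ have modulus at most $N^{-c_2}$, where $c_2\le1/400$, and its rows and columns have squared norm at most $N^\varepsilon$;

\noindent{\rm(2)} $\tr R_zR_w^*=K^2/(K+D_{zw})+O(N^{1/2-\varepsilon/3})$ if $|z-w|\le N^{-1/3}$;

\noindent{\rm(3)} $\|R_zR_z^*\|_2^2=N^2\Delta(1+O(N^{-\varepsilon/3}))$ and $\|R_zR_w^*\|_2^2\le CN^{2\varepsilon}|z-w|^{-2}+CN^{1-c_1}$;

\noindent{\rm(4)} both bounds of Lemma~\ref{ltheta} hold for $R_z$.
\end{lemma}

\pf By induction and the maximum principle, $M$ is analytic and the pivots are bounded by $\tau_1$ in the whole disc. Let $\ell_1$ be the largest integer with $d^{\ell_1}\le\mu^{-1/2}$. At time $K_0$, let $\mathcal I$ be the set of free rows joined to a free column by a walk of length at most $\ell_1$. By Lemma~\ref{llocal}(4), $|\mathcal I|\le\mu^{-2/3}$.

Reveal the partners $\mathcal J$ of these rows, and let $\mathcal F$ be generated by everything revealed. With probability $1-o(1)$ the columns of $W$ in $\mathcal J$ vanish, so $|M_{xb}|\le\mu$ for all $b\in\mathcal J$. Then $\|M_{\mathcal I\mathcal J}\|\le1/2$ in the disc. Eliminating these pairs deletes their rows and columns and adds
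\[
M_{\cdot\mathcal J}(I-M_{\mathcal I\mathcal J})^{-1}M_{\mathcal I\cdot}\,.
\]
Call the result $J+R_z$. The statement on zeros follows as in Lemma~\ref{lalg}(1).

The rows of $M_{\cdot\mathcal J}$ and the columns of $M_{\mathcal I\cdot}$ have bounded $\ell^1$ norms, by \eqref{H1} and Lemma~\ref{llocal}(4). So the added matrix has entries $O(\mu)$, and rows and columns of norm $\prec1$. Outside the rows $\mathcal I$, the entries of $M$ are $O(\mu+\tau^{\ell_1})$. This proves (1).

After padding with zeros, $\|R_z-M_z\|_2\le N^{1/400}$. Hence (2)--(4) follow from Lemmas~\ref{lboot} and \ref{ltheta}. For (4) we use the formula, valid for $H\ge0$,
\begin{equation}\label{var}
\tr\min(H,h)=\min_{\mathcal P}\{h\operatorname{rank}\mathcal P+\tr(I-\mathcal P)H\},
\end{equation}
where $\mathcal P$ runs over the orthogonal projections.\done

For the rest of this subsection we condition on $\mathcal F$, and all estimates are uniform on the event of Lemma~\ref{lred}. Put
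\[
x(z)=\Delta^{-1/2}(|z|^{-2}-1),\quad x_*=\sqrt{\ln N},\quad\omega=N^{-1/2}\ln^3N,\quad t=\frac{N\sqrt\Delta}K\asymp N^{-\varepsilon}.
\]
A {\it patch} is a disc of radius $3\omega$ centered on the unit circle. Its {\it core} consists of the points within $\omega$ of the center for which $x_*/2\le x(z)\le x_*^2$. A {\it group} is a union of one or two patches, of diameter at most $N^{-1/3}$. Its core is the union of their cores.

Fix a group. Place $\lceil\ln^2N\rceil$ equally spaced points $z_j$ on the circle of radius $6\omega$ around each center. The discretized Cauchy formula gives $R_z=\sum a_j(z)R_{z_j}+O(N^{-10})$ on the group, with $\sum|a_j|^2\le1$. Let the columns of $U$ be orthonormal eigenvectors of $\sum R_{z_j}R_{z_j}^*$ for its eigenvalues above $h$. Define $V$ in the same way from $\sum R_{z_j}^*R_{z_j}$. Let $r$ be the larger of the two ranks, and set
\[
\Sigma_z=K^{-1/2}U^*R_zV,\qquad E_z=R_z-\sqrt K\,U\Sigma_zV^*.
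\]
The left side of \eqref{var} is subadditive in $H$, and $UU^*\le h^{-1}\sum R_{z_j}R_{z_j}^*$. Hence, on the group,
\begin{equation}\label{lowrank}
\|E_z\|^2\le5h,\qquad rh+\|E_z\|_2^2\le N^{1/2-2\delta+3\varepsilon},\qquad|U_x|^2,\ |V_y|^2\le N^{7\delta}/K,
\end{equation}
where $U_x,V_y$ denote rows. In particular $r\le N^{5\delta}$. The entries of $E_z$ have modulus at most $2N^{-c_2}$, and its rows and columns have squared norm $O(N^{7\delta})$. Lemma~\ref{lred} gives
\begin{equation}\label{Sig}
\begin{gathered}
\tr\Sigma_z\Sigma_w^*=\frac K{K+D_{zw}}+O(tN^{-\varepsilon/3}),\qquad\|\Sigma_z\|_2^2=1-tx(z)+O(tN^{-\varepsilon/3}),\\
\|\Sigma_z\Sigma_z^*\|_2=t(1+O(N^{-\varepsilon/3})),\qquad\|\Sigma_z\|^2\le CtN^{-\varepsilon/6}.
\end{gathered}
\end{equation}

To discard $E_z$ we need a moment bound that does not deteriorate with $r$. A Ginibre matrix will mean one with i.i.d.\ standard real or complex Gaussian entries. Let $\vartheta=N^{-2\varepsilon}$.

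\begin{lemma}\label{lfock}
Let $\Sigma$ have rank at most $r$ and $\|\Sigma\|_2^2\le1-4\vartheta$. Put $F(G)=\det(I-G\Sigma)$ and $\Psi(G,v)=\E|F(G+\sqrt vZ)|^2$, where $Z$ is complex Ginibre.

\noindent{\rm(1)} $|F(G)|^2\le\Psi(G,v)$ and $|F(G+\xi)-F(G)|^2\le(e^{\|\xi\|_2^2/v}-1)\Psi(G,v)$.

\noindent{\rm(2)} Let $G$ be a sum of at most $K$ adapted increments $\xi_k$ of rank at most one, where $K\ge1/\vartheta$. Suppose that, conditionally on the past,
\[
\E|\tr A\xi_k|^2\le(1+\vartheta)\|A\|_2^2/K\ \text{ for all }A,\qquad r\|\xi_k\|^2\le\vartheta K^{-1/2},\qquad\|\E\xi_k\|_2\le a_k,
\]
where the $a_k$ are deterministic and $\sum a_k\le\sqrt\vartheta$. Then $\E\Psi(G,\vartheta)^q\le N^{C_q\varepsilon}$ for each integer $q\ge1$. The same holds for $G=V^*XU$, where $X$ is real or complex Ginibre and $U,V$ are isometries.
\end{lemma}

\pf Part (1) is the Cauchy--Schwarz inequality applied to the Taylor series of $F$ at $G$, since monomials in $Z$ are orthogonal. Expanding in the minors of $Z$ gives
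\begin{equation}\label{dual}
\Psi(G,v)=\int_0^\infty e^{-u}\det H_u\,du,\qquad H_u=Y^*Y+uv\Sigma^*\Sigma,\quad Y=I-G\Sigma.
\end{equation}
The function $F$ is affine along rank-one directions. So for $\xi$ of rank one,
\[
\Psi(G+\xi,v)=\Psi+2\re\tr A\xi+\mathcal Q(\xi),\qquad\mathcal Q(\xi)=\E_Z|\partial_\xi F(G+\sqrt vZ)|^2,
\]
where $A=-\int e^{-u}(\det H_u)\Sigma H_u^{-1}Y^*du$. The trace of the form $\mathcal Q$ is $\partial_v\Psi$. As a function of $v$, $\Psi$ is a polynomial of degree at most $r$ with nonnegative coefficients. Hence $\mathcal Q(\xi)\le r\|\xi\|^2\Psi/v$. Next,
\[
\|\Sigma H_u^{-1}Y^*\|_2^2\le\tr\Sigma H_u^{-1}\Sigma^*=v^{-1}\partial_u\ln\det H_u.
\]
The Cauchy--Schwarz inequality and an integration by parts in $u$ give $\|A\|_2^2\le\Psi^2/v$.

Let $G_k$ be the partial sum when $k$ steps remain. Put $v_k=\vartheta+(1+\vartheta)k/K$ and $\Psi_k=\Psi(G_k,v_k)$. Apply the above at $(G_k,v_{k-1})$. By convexity in $v$, $\Psi_k\ge\Psi+\E\mathcal Q(\xi_k)$. The relative increment $(2\re\tr A\xi_k+\mathcal Q(\xi_k))/\Psi$ is bounded and has second moment at most $C/(Kv_{k-1})$. Therefore
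\[
\E\Psi_{k-1}^q\le\Psi_k^q\Big(1+\frac{C_q}{Kv_{k-1}}+\frac{C_qa_k}{\sqrt\vartheta}\Big).
\]
The product of these factors is at most $\vartheta^{-C_q}$. By \eqref{dual}, $\Psi(0,1+2\vartheta)\le1/\vartheta$. This proves the bound.

For the last claim, take $\xi_k=K^{-1/2}V^*x_ky_k^TU$, where $x_k,y_k$ have independent uniform signs or phases. Let $K\to\infty$ and use Fatou's lemma.\done

For a group, write $F(z,\zeta;G)=\det(I-\zeta G\Sigma_z)$, where $z$ is in the core and $|\zeta|\le1$. Let $G_\Pi=\sqrt K\,V^*\Pi_KU$.

\begin{lemma}\label{lremove}
With probability $1-o(N^{-p})$, the function $\det(I-\zeta R_z\Pi_K)$ is a nonvanishing analytic multiple of an analytic function $\tilde F(z,\zeta)$ with
\[
\sup_{z,\zeta}|\tilde F(z,\zeta)-F(z,\zeta;G_\Pi)|\le CN^{-\delta/4}.
\]
\end{lemma}

\pf We enlarge $E_z$ by a complex factor $\chi$, bound the resulting determinant, and apply Schwarz's lemma in $\chi$. Let $|\chi|\le N^{\delta/2}$ and put
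\[
h_1=5N^\delta h,\quad r_1=N^{4\delta+3\varepsilon},\quad\eta=N^{-\delta/2},\quad\Lambda=N^{15\delta},\quad\nu=N^{-c_2/2}.
\]
Then $r_1h_1\le\eta K$.

{\it Step 1.} Run \eqref{rec} from $M=J+\chi E_z$, for times $k$ from $K$ down to $k_1=\lceil\nu^{-1/2}\rceil$. Write the current matrix as $M=J+E$. Carry along the block matrix $X=[U,\chi E_z/\sqrt{h_1}]$ by $X'=LX$. Its columns keep zero sums. By Lemma~\ref{lalg}, $E/\sqrt{h_1}$ is the second block of $X$ multiplied on the right by a contraction. Do the same for $M^*$, starting from $[V,\bar\chi E_z^*/\sqrt{h_1}]$.

Put $\Gamma_k=(K/k)X^*X$ and $\sigma_k=\Lambda\sqrt{k/K}+\sqrt\nu$. We claim that w.v.h.p., for both $M$ and $M^*$ and all $k,z,\chi$,
\begin{equation}\label{sub}
|E_{xy}|\le\nu,\quad|Ee_y|^2\le\sigma_k,\quad|X_x|^2\le\frac\Lambda K,\quad\|\Gamma_k-\Gamma_K\|\le\eta^{1/3},\quad\tr\Gamma_k\le2r_1.
\end{equation}
By \eqref{lowrank} these bounds hold at time $K$ with room to spare. We stop when one of them fails. As in Lemma~\ref{lboot}, we use a net in a parameter domain that shrinks by $N^{-2}$ at each step. Before stopping,
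\[
\|X\|^2\le\frac{3k}K,\qquad\|E\|^2\le\frac{3h_1k}K,\qquad\|M\|_2^2\le3\eta k,\qquad|M^*e_x|^2\le\frac1k+\frac{h_1\Lambda}K.
\]
With $\varphi=(1-M_{ab})^{-1}$, Lemma~\ref{lalg} gives
\begin{align*}
E'_{xy}-E_{xy}&=\varphi(E_{xb}E_{ay}+E_{xb}/k+E_{ay}/k)+O(\nu/k^2),\\
|M'e_y|^2-|Me_y|^2&=2\re\varphi(M^*M)_{yb}M_{ay}+|\varphi|^2\tilde B_{bb}|M_{ay}|^2,\\
X'_x-X_x&=\varphi M_{xb}X_a,\\
X'^*X'-X^*X&=\varphi X^*Ee_bX_a+(\varphi X^*Ee_bX_a)^*+|\varphi|^2\tilde B_{bb}X_a^*X_a.
\end{align*}
The second line is needed only for $k\ge1/\nu$, because $|Ee_y|^2\le k\nu^2$.

The terms linear in $\varphi$ have second moments, in the sense used to define a noise, at most a constant times
\[
\nu^{5/2}/k,\qquad\eta\sigma_k^2/k,\qquad\eta\Lambda/(kK),\qquad\eta k/K^2,
\]
respectively. For the first we used $\min(\sigma_k,k\nu^2)^2\le Ck\nu^{5/2}$. For the last, the two matrix second moments are at most constant multiples of $k^{-2}\|X\|_2^2X^*EE^*X$ and $k^{-2}\|X^*E\|_2^2X^*X$. The trace of that term has second moment at most $Ck^{-2}\|XX^*E\|_2^2\le C\eta k/K^2$.

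If $\varphi$ were $1$, these terms would have mean zero, except for a mean $2/k^2$ in the second line. Since $\E|\varphi-1|^2\le C\eta/k$, the Cauchy--Schwarz inequality controls their true means. The two terms containing $\tilde B_{bb}$ have means $-(1+O(\eta))|Me_y|^2/k$ and $-(1+O(\eta))X^*X/k$, the latter in the order of positive matrices. Finally, the four increments are at most $\Lambda^2\nu^{1/4}$ times $\nu$, $\sigma_k$, $\sqrt{\Lambda/K}$ and $k/K$, respectively.

It follows that the increments of $E_{xy}$, $X_x$, $\Gamma_k$ and $\tr\Gamma_k$ are noises of sizes $\nu^{5/4}$, $\sqrt{\eta\Lambda/K}$, $\sqrt\eta$ and $\sqrt\eta\,r_1$. Also $|M'e_y|^2-(1-1/k)|Me_y|^2$ is a noise of size $\sqrt\eta\,\sigma_k$. Lemma~\ref{lnoise} improves each bound in \eqref{sub}, and the claim follows.

{\it Step 2.} At time $k_1$ we have $\|E\|\le k_1\nu\le1/2$. The chain performs Gaussian elimination on the system $(\Pi_K^T-J-\chi E_z)Y=U$. So $I-\chi E_z\Pi_K$ is invertible, and
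\[
G(z,\chi):=\sqrt K\,V^*\Pi_K(I-\chi E_z\Pi_K)^{-1}U=\sum_{k>k_1}\xi_k+\xi_0,\qquad\xi_k=\sqrt K\,\varphi V_b^*U_a.
\]
Here $U_a,V_b$ are rows of the current first blocks. The term $\xi_0$ comes from the last $k_1$ pairs, and $\|\xi_0\|_2\le2k_1\Lambda/\sqrt K\le N^{-1/5}$. By \eqref{sub},
\[
\E|\tr A\xi_k|^2\le(1+\eta^{1/4})\frac{\|A\|_2^2}K,\qquad\|\xi_k\|\le\frac{2\Lambda}{\sqrt K},\qquad\|\E\xi_k\|_2\le C\sqrt{\frac\eta{kK}}.
\]
So Lemma~\ref{lfock} applies whenever $z$ is within $N^{-1/2}$ of the core and $|\zeta|\le1+1/N$. On the event \eqref{sub}, the analytic function $\det(I-\zeta G(z,\chi)\Sigma_z)$ thus has $2q$th moment at most $N^{C_q\varepsilon}$ at each point.

By the mean value inequality, its supremum over the core, $|\zeta|\le1$ and $|\chi|\le N^{\delta/2}/2$ has $2q$th moment at most $N^{C+C_q\varepsilon}$. Choose $q$ large in terms of $p$ and $\delta$. Then this supremum is at most $N^{\delta/4}$ with probability $1-o(N^{-p})$. By Schwarz's lemma, the values at $\chi=\zeta$ and $\chi=0$ differ by $O(N^{-\delta/4})$. Let $\tilde F$ be the value at $\chi=\zeta$. Then $\det(I-\zeta R_z\Pi_K)=\det(I-\zeta E_z\Pi_K)\tilde F$, and $G(z,0)=G_\Pi$.\done

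A family of groups is {\it separated} if the groups and their complex conjugates are all at mutual distance at least $N^{-1/2+60\delta}$.

\begin{lemma}\label{ltransfer}
Take at most $p$ groups, with functions $\tilde F_i$ as in Lemma~\ref{lremove}. Let $F_i=F_i(\cdot\,,\cdot\,;G_i)$, where $G_i=V_i^*XU_i$ and $X$ is real Ginibre. For a Borel set $\mathcal A$ of tuples of continuous functions, let $\mathcal A^+$ be its $N^{-\delta/5}$-neighborhood in the supremum norm. Then, uniformly in $\mathcal A$,
\[
\PP\big((\tilde F_i)\in\mathcal A\big)\le(1+o(1))\PP\big((F_i)\in\mathcal A^+\big)+N^{-p},
\]
and the same holds with $\tilde F_i$ and $F_i$ exchanged. If the groups are separated, the $G_i$ may instead be taken to be independent complex Ginibre matrices.
\end{lemma}

\pf Regard $\mathbf G_\Pi=(G_{\Pi,i})$ and $\mathbf G=(G_i)$ as real vectors of dimension $O(N^{10\delta})$. For separated groups and $i\ne j$, Lemma~\ref{lred}(3) gives
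\[
\|V_i^*V_j\|_2^2\le h^{-2}\sum\|R_zR_w^*\|_2^2\le N^{-100\delta},
\]
where the sum is over the interpolation points of the two groups. The same bound holds for $V_i^*\bar V_j$, including $i=j$. Hence the covariances of the two versions of $\mathbf G$ differ entrywise by $O(N^{-50\delta})$. Let $\mathbf C$ be the covariance of the version in use.

Reveal the pairs in random order. The martingale of $\mathbf G_\Pi$ has increments $\sqrt K\frac k{k-1}V_{i,b}^*U_{i,a}$, where the free rows of $U_i,V_i$ have been recentered to sum to zero. These increments have norm $O(N^{7\delta}/\sqrt K)$. By Hoeffding's inequality for sampling without replacement \cite{Hoef}, w.v.h.p.\ their conditional covariance is $(\mathbf C+O(N^{-50\delta}))/K$ entrywise for all $k\ge N^{0.4}$. By Azuma's inequality, the remaining increments sum to $O(N^{-0.04})$ w.v.h.p.

For a Borel set $\mathcal B$ of vectors and an independent standard Gaussian vector $\mathbf Z$, let
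\[
u(\mathbf x,v)=\PP\big(\mathbf x+\sqrt v\,\mathbf G+N^{-7\delta}\mathbf Z\in\mathcal B\big)+N^{-2p}.
\]
Differentiate the density of $\mathbf Z$ in a unit direction, and truncate that coordinate at $\ln N$. This bounds the derivatives of $u$ in $\mathbf x$ of order $j\le4$ by $N^{8j\delta}u$. Also $\partial_vu=\frac12\sum\mathbf C_{ij}\partial_i\partial_ju$.

Evaluate $u(\cdot\,,k/K)$ along the martingale. By Taylor's formula, in each step with $k\ge N^{0.4}$ its conditional mean changes by a factor $1+O(N^{-14\delta}/K)$. The total factor is $1+o(1)$. Moreover $N^{-7\delta}|\mathbf Z|+(N^{0.4}/K)^{1/2}|\mathbf G|=o(N^{-\delta})$ w.v.h.p. Applying this to the $\frac12N^{-\delta}$-neighborhood of $\mathcal B$, we get
\[
\PP(\mathbf G_\Pi\in\mathcal B)\le(1+o(1))\PP\big(\operatorname{dist}(\mathbf G,\mathcal B)\le N^{-\delta}\big)+o(N^{-p}),
\]
and the same with $\mathbf G_\Pi$ and $\mathbf G$ exchanged.

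By Lemma~\ref{lfock}(2) and the mean value inequality, with probability $1-o(N^{-p})$ we have $\Psi(G_i,\vartheta)\le N^\delta$ for all $i,z,\zeta$. By Lemma~\ref{lfock}(1), moving $\mathbf G$ by $N^{-\delta}$ then moves each $F_i$ by at most $N^{-\delta/4}$. Together with Lemma~\ref{lremove}, this proves both inequalities.\done

It remains to study the Gaussian determinants. The first bound is crude but includes the real case.

\begin{lemma}\label{lcrude}
Let $\Omega$ be a subset of a group and $1\le x_0\le\ln N$. Let $S_z$ be any matrix that is analytic within $N^{-1/2}$ of $\Omega$ and satisfies there
\[
\|S_z\|_2^2\le1-tx_0,\qquad\|S_zS_z^*\|_2\le2t,\qquad\|S_z\|^2\le CtN^{-\varepsilon/6}.
\]
Let $G$ be real or complex Ginibre. There is an absolute $c_*>0$ such that, for each integer $q\ge1$ and all $a>0$,
\[
\PP\Big(\inf_{z\in\Omega,\,|\zeta|\le1}|\det(I-\zeta GS_z)|\le N^{-a}\Big)\le N^{C_q\varepsilon}\big(e^{-c_*x_0^2/q}+N^{-2qa}\big).
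\]
\end{lemma}

\pf Write $\det(I-\zeta GS)=\sum a_i\zeta^i$, and write its reciprocal as $\sum b_j\zeta^j$. By orthogonality of minors, $\E|a_i|^2\le\|S\|_2^{2i}\le e^{-itx_0}$. We claim that, with $k=qj\le t^{-1}\ln N$ and an absolute $C$,
\begin{equation}\label{hk}
\E|b_j|^{2q}\le(k+1)^{4q^2}\exp(-ktx_0+Ck^2t^2).
\end{equation}

Pad $S$ to a square matrix and write $S=O_1S_0O_2$, with $O_1,O_2$ unitary and $S_0\ge0$ diagonal. For a standard complex Gaussian vector $g$,
\[
b_j=\E_g\big(g^*S_0^{1/2}O_2GO_1S_0^{1/2}g\big)^j/j!.
\]
Take $2q$ independent copies $g_i$. Put $\mathbf x_i=O_2^TS_0^{1/2}\bar g_i$ and $\mathbf y_i=O_1S_0^{1/2}g_i$ for $i\le q$, and use the complex conjugates of these expressions for $i>q$. Let $\mathcal X=(\mathbf x_i^T\mathbf x_l)$ and $\mathcal Y=(\mathbf y_i^T\mathbf y_l)$.

Averaging over $G$ first, $\E|b_j|^{2q}$ is the expected coefficient of $\prod u_i^j$ in $\exp(\frac12\sum u_iu_l\mathcal X_{il}\mathcal Y_{il})$. In the complex case the sum is restricted to $i,l$ in different halves. By Cauchy's estimate on the torus,
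\[
\E|b_j|^{2q}\le\frac{\E(\|\mathcal X\|_2\|\mathcal Y\|_2)^k}{2^kk!}\le\frac{(\E\|\mathcal X\|_2^{2k}\,\E\|\mathcal Y\|_2^{2k})^{1/2}}{2^kk!}.
\]
Now $\|\mathcal Y\|_2^{2k}$ is $\binom{k+4q^2-1}k$ times the average of $|\tr Z\mathcal Y|^{2k}$ over complex $2q\times2q$ matrices with $\|Z\|_2=1$. We have $\tr Z\mathcal Y=\mathbf g^T\mathbf S\mathbf g$, where $\mathbf g$ is standard complex Gaussian and $\mathbf S$ is symmetric. Each of the four blocks of $\mathbf S$ is the tensor product of a block of $(Z+Z^T)/2$ with a matrix $S_0^{1/2}OS_0^{1/2}$, $O$ unitary. By H\"older's inequality, the singular values $\sigma_i$ of $\mathbf S$ satisfy
\[
\sum\sigma_i^2\le\|S\|_2^2,\qquad\sum\sigma_i^4\le Ct^2,\qquad\max\sigma_i\le4\|S\|.
\]
Takagi's factorization and the multinomial theorem give, with independent standard real Gaussians $\gamma_i$,
\[
\frac{\E|\mathbf g^T\mathbf S\mathbf g|^{2k}}{2^kk!}=\E\Big(\sum\sigma_i^2\gamma_i^2\Big)^k\le\E e^{k(\sum\sigma_i^2\gamma_i^2-1)}\le e^{-ktx_0+Ck^2t^2}.
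\]
The same applies to $\mathcal X$, and \eqref{hk} follows.

Let $j_0=\lfloor cx_0/(qt)\rfloor$ with a small absolute $c$. For $j\le j_0$, \eqref{hk} gives $(\E|b_j|^{2q})^{1/2q}\le N^{C_q\varepsilon}e^{-jtx_0/4}$. For $|\zeta|\le1$,
\[
\Big|\det(I-\zeta GS)\sum_{j\le j_0}b_j\zeta^j-1\Big|\le\sum_{j\le j_0<i+j}|a_ib_j|.
\]
The right side has mean at most $N^{C_q\varepsilon}e^{-j_0tx_0/4}$, and $\sum_{j\le j_0}|b_j|$ has $2q$th moment at most $N^{C_q\varepsilon}$. Both quantities are subharmonic in $z$, so taking suprema over $\Omega$ costs only a power of $\ln N$. The event in the lemma requires the first to be at least $1/2$ or the second to be at least $N^a/2$. Markov's inequality completes the proof.\done

In the last two lemmas $G$ is complex Ginibre and $F(z)=\det(I-G\Sigma_z)$.

\begin{lemma}\label{lKR}
At a point $z$ of the core, with $x=x(z)$, the zeros of $F$ have intensity
\[
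(1+o(1))\mathcal R(x)+O(N^{-10}),\qquad\mathcal R(x)=\frac{e^{-x^2/2}}{\pi\sqrt{2\pi}\,\Delta x}.
\]
The zeros that are accompanied by a second zero in the core have intensity at most $N^{-c_3}\mathcal R(x)+O(N^{-10})$, with an absolute $c_3\in(0,1/2)$.
\end{lemma}

\pf Apply the Kac--Rice formula \cite[Chapter 6]{AW} to the equation $(I-G\Sigma_z)u=0$, where $u$ is a unit vector modulo phase, of dimension $r_0\le r$. At a solution, the complex Jacobian in $(z,u)$ has modulus $|\partial F(z)|$. By Sard's theorem the zeros are almost surely simple. The density of $G\Sigma_zu$ at $u$ is $(\pi|\Sigma_zu|^2)^{-r_0}\exp(-|\Sigma_zu|^{-2})$.

Let $g$ be a standard complex Gaussian vector and let $Y=|\Sigma_zg|^2$ have density $p_Y$. The joint density of $Y$ and the direction of $g$ at $(s,u)$ is
\begin{equation}\label{joint}
\pi s^{r_0-1}(\pi|\Sigma_zu|^2)^{-r_0}\exp(-s|\Sigma_zu|^{-2}).
\end{equation}
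Hence the intensity is
\begin{equation}\label{KR}
\pi^{-1}p_Y(1)\,\E\big(|\partial F(z)|^2\,\big|\,Y=1\big),\qquad G=gv^*+G_1(I-vv^*),\quad v=\Sigma_zg,
\end{equation}
where $G_1$ is an independent complex Ginibre matrix. For accompanied zeros we insert the indicator of a second zero.

The variable $Y$ is a weighted sum of independent exponential variables. By \eqref{Sig}, its mean is $1-tx+O(tN^{-\varepsilon/3})$, its standard deviation is $t(1+O(N^{-\varepsilon/3}))$, and its weights are $O(tN^{-\varepsilon/6})$. Tilt its law exponentially so that the mean becomes $1$. The density at $1$ changes by the factor $\exp(x^2/2+O(x^3N^{-\varepsilon/6}))$. After standardization, the tilted characteristic function converges to $e^{-s^2/2}$ and is dominated by $(1+s^2/2)^{-1}$. Fourier inversion gives
\[
p_Y(1)\sim e^{-x^2/2}/(\sqrt{2\pi}\,t).
\]

Gaussian concentration and a net show that w.v.h.p., for all $w$ in the group,
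\begin{equation}\label{good}
\begin{gathered}
|v^*\Sigma_wg-\tr\Sigma_w\Sigma_z^*|\le t\ln^2N,\qquad|\Sigma_w^*v|\le t\ln N,\\
|(\Sigma_w-\Sigma_z)g|\le\|\Sigma_w-\Sigma_z\|_2\ln N+1/N.
\end{gathered}
\end{equation}
These bounds hold w.v.h.p.\ simultaneously for all multiples $sg$ with $|s-1|\le1/N$. For $1-1/N\le s\le1$, the density \eqref{joint} is at least half its value at $s=1$. Also $F$ is affine in the column $Gv$, so \eqref{dual} and Cauchy's estimate give $\E(|\partial F(z)|^2\mid g)\le N^C(1+|g|^2)$. Thus the failure of \eqref{good} contributes $O(N^{-10})$ to \eqref{KR}, and we may assume \eqref{good}.

We factor the determinant as
\[
F(w)=(1-v^*\Sigma_wg)\det(I-G_1S_w),\qquad S_w=\Sigma_w+\frac{(\Sigma_w-\Sigma_z)g}{1-v^*\Sigma_wg}\,v^*\Sigma_w.
\]
First let $|w-z|\ge\omega$. Then $D_{wz}\sim-N(w-z)/z$, and $b:=\min(1,|D_{wz}|/K)\ge ct\ln^3N$. By \eqref{Sig} and \eqref{good},
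\[
1-v^*\Sigma_wg\sim\frac{D_{wz}}{K+D_{wz}},\qquad\|\Sigma_w-\Sigma_z\|_2^2\le Cb^2+CtN^{-\varepsilon/3}.
\]
For the second estimate we used $2\re D_{wz}\le D_{zz}+D_{ww}$. It follows that $\|S_w-\Sigma_w\|^2\le tN^{-\varepsilon/5}$.

In the disc $|w-z|\le\omega$, the maximum principle gives $(1-v^*\Sigma_wg)/(w-z)\sim-N/(Kz)$. So $S_w$ is analytic there, and the bound on $S_w-\Sigma_w$ persists. Since this difference has rank one,
\[
\|S_w\|_2^2=1-tx(w)+O(tN^{-\varepsilon/6}),
\]
and $S_w$ satisfies the hypotheses of Lemma~\ref{lcrude} on the core with $x_0=x_*/3$.

By \eqref{dual}, the inequalities $s-s^2/2\le\ln(1+s)\le s$, and $x\to\infty$, we have $\E|\det(I-G_1S_z)|^2\sim1/(tx)$. So the main term of \eqref{KR} is asymptotic to
\[
\pi^{-1}p_Y(1)(N/K)^2(tx)^{-1}\sim\mathcal R(x).
\]
A second zero of $F$ is a zero of $\det(I-G_1S_w)$. By Lemma~\ref{lcrude} this has probability at most $N^{C\varepsilon-c_*/9}$. By Lemma~\ref{lfock}, $\E|\det(I-G_1S_z)|^4\le N^{C\varepsilon}$. The Cauchy--Schwarz inequality gives the second claim.\done

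Fix $y\in\mathbb R$. An eigenvalue $\rho/z$ is counted in Theorem~\ref{t1} exactly when $x(z)>x_N$, for a threshold $x_N=(\beta(\Delta)+y)(-\ln\Delta)^{-1/2}+O(N^{-1/2}\ln N)$. Thus
\begin{equation}\label{xN}
x_N\sim x_*,\qquad\frac{e^{-x_N^2/2}}{\sqrt{2\pi\Delta}\,x_N^2}\to e^{-y}.
\end{equation}
Let $q_0$ be a large integer depending on $\delta$, and put $A_0=2\sqrt{q_0/c_*}$. A {\it cell} is a set
\[
\cC=\{z:\ \arg z\in\mathcal I,\ x_N<x(z)\le A_0x_*\},
\]
where $\mathcal I$ is an arc of length between $N^{-1/2}$ and $2N^{-1/2}$. Its patch is centered at the midpoint of the arc. Let $\iota=N^{-1/2}\ln^{-2}N$, and let $\cC^+$ and $\cC^-$ be $\cC$ enlarged and shrunk by $\iota$. The area element is $(1+o(1))\frac12\sqrt\Delta\,dx\,d\arg z$. So Lemma~\ref{lKR} and \eqref{xN} give
\begin{equation}\label{mean}
\E\,\#\{\text{zeros of }F\text{ in }\cC^\pm\}\sim\frac{e^{-y}}{2\pi}|\mathcal I|.
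\end{equation}

\begin{lemma}\label{lstable}
Consider a group formed by the patches of one or two cells. With probability at least $1-N^{-1/2-c_3/2}$, the following holds for every analytic $\tilde F$ within $N^{-\delta/5}$ of $F$ on the core. The function $\tilde F$ has at most one zero in the union of the cells. It has a zero in a cell $\cC$ if $F$ has one in $\cC^-$, and only if $F$ has one in $\cC^+$.
\end{lemma}

\pf For each cell let $z_*$ be the point on its middle ray with $x(z_*)=A_0x_*$. Let $\mathbb D$ be the largest disc around $z_*$ on which $x\ge(1-c_3/4)x_*$. By Lemma~\ref{lKR}, with probability $1-o(N^{-1/2-c_3/2})$, $F$ has at most one zero $z_0$ in the union of these discs. By Lemmas~\ref{lfock} and \ref{lcrude} with $q=q_0$, with probability $1-o(1/N)$,
\[
\sup_{\mathbb D}|F|\le N^{1/q_0},\qquad|F(z_*)|\ge N^{-1/q_0}.
\]
If $z_0\in\mathbb D$, divide $F$ by the Blaschke factor of $z_0$ in $\mathbb D$. Call the resulting function $F_0$. Then $\ln(N^{1/q_0}/|F_0|)$ is nonnegative and harmonic in $\mathbb D$, and is at most $2q_0^{-1}\ln N$ at the center. By Harnack's inequality it is at most $CA_0q_0^{-1}\ln N\le Cq_0^{-1/2}\ln N$ within $3\iota$ of the cell.

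At distance at least $\iota$ from $z_0$, the Blaschke factor has modulus at least $\ln^{-3}N$. If $q_0$ is large, then $|F|\ge N^{-\delta/10}$ at all points within $3\iota$ of the cells whose distance from $z_0$ is at least $\iota$. So a zero of $\tilde F$ in the cells must lie within $\iota$ of $z_0$. Rouch\'e's theorem on the circle $|z-z_0|=\iota$ gives the assertions.\done

\subsection{Proofs of Theorems~\ref{t1} and \ref{t2}}

\noindent{\it Proof of Theorem~\ref{t1}.} Let $\mathcal N$ be the number of zeros of $f$ with $x(z)>x_N$. We work conditionally on $\mathcal F$, on the event of Lemma~\ref{lred}, and proceed in three steps.

{\it Step 1.} We exclude the zeros with $x(z)\ge A_0x_*$. Cover the circle $x(z)=A_0x_*$ by the cores of $O(\sqrt N)$ patches. For each patch, apply the real version of Lemma~\ref{ltransfer}. Then apply Lemma~\ref{lcrude} with $S_z=U\Sigma_zV^*$, $q=q_0$, $a=1/q_0<\delta/5$ and $x_0=A_0x_*/\sqrt2$. Each patch has failure probability $O(1/N)$.

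Thus, with probability $1-o(1)$, $\det(I-\zeta R_z\Pi_K)\ne0$ for all $z$ on the circle and all $0\le\zeta\le1$. The number of zeros inside the circle is then independent of $\zeta$. It is zero at $\zeta=0$.

{\it Step 2.} We exclude the zeros with $x_N<x(z)\le A_0x_*$ whose argument is within $2N^{-1/2+70\delta}$ of $0$ or $\pi$. This region is covered by $O(N^{70\delta})$ cores. Use the same two lemmas with $q=1000$, $a=\delta/10$ and $x_0=x_*/3$. The probability of such a zero is at most
\[
N^{70\delta+C\varepsilon}\big(N^{-c_*/9000}+N^{-200\delta}\big)=o(1).
\]

{\it Step 3.} Since $f$ has real coefficients, it remains to count the zeros in the upper half plane. Divide the remaining angles into {\it blocks} of length $(1+o(1))N^{-1/2+70\delta}$, separated by gaps of length $2N^{-1/2+60\delta}$. Divide the blocks and gaps into cells. A cell or block is {\it hit} if it contains a zero of $f$.

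Groups taken from different blocks are separated, so the complex version of Lemma~\ref{ltransfer} applies to them. Use its two inequalities together with Lemma~\ref{lstable} and \eqref{mean}. By the second part of Lemma~\ref{lKR}, the expectation in \eqref{mean} is asymptotic to the probability of a zero. For cells $\cC_1,\dots,\cC_j$ in distinct blocks, with $j\le p$, we obtain
\begin{equation}\label{hit}
\PP(\cC_1,\dots,\cC_j\text{ are hit})=(1+o(1))\prod_{i=1}^j\frac{e^{-y}|\mathcal I_i|}{2\pi}.
\end{equation}
If $\cC_0$ is any cell in the block of $\cC_1$, we put these two cells in one group. The same lemmas give
\begin{equation}\label{two}
\PP(\cC_0\cup\cC_1\text{ contains at least two zeros, and }\cC_2,\dots,\cC_j\text{ are hit})=O(N^{-j/2-c_3/2}).
\end{equation}

Formula \eqref{hit} with $j=1$ also holds for cells in the gaps. The gaps have total length $o(1)$, so with probability $1-o(1)$ none of them is hit. A block has $O(N^{70\delta})$ cells, and $70\delta<c_3/2$. By \eqref{two} with $j=1$, with probability $1-o(1)$ no block contains two zeros. Hence $\mathcal N=2H$ with probability $1-o(1)$, where $H$ is the number of blocks hit.

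By inclusion--exclusion and \eqref{two}, the probability that $j$ given blocks are all hit is asymptotic to the sum of \eqref{hit} over their cells. The blocks have total length $\pi-o(1)$, and each has length $o(1)$. Therefore
\[
\E\binom Hj\to\frac{(e^{-y}/2)^j}{j!},\qquad1\le j\le p.
\]
By Bonferroni's inequalities, for every $k$,
\begin{equation}\label{cond}
\big|\PP(\mathcal N=2k\mid\mathcal F)-\PP(Z_y=k)\big|\le\epsilon_{k,p}+o(1)
\end{equation}
on an event of probability $1-o(1)$, where $\epsilon_{k,p}\to0$ as $p\to\infty$. The variable $\mathcal N$ does not depend on $p$ or $\varepsilon$. Take expectations, let $N\to\infty$, and then let $p\to\infty$. This proves the theorem.\done

\noindent{\it Proof of Theorem~\ref{t2} and Corollary~\ref{cor}.} Let $N_r=n_rd_r$ and $d_*=\prod d_r=\prod d'_r$. In the configuration model, $A_r=S_r\Pi^{(r)}S'_r$, where $\Pi^{(r)}$ is a uniform permutation matrix of size $N_r$. The $0$--$1$ matrices $S_r$ and $S'_r$ attach $d_r$ and $d'_r$ half-edges to each vertex of layers $r$ and $r+1$, respectively.

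The degrees are bounded, so the event that $A_r$ has entries in $\{0,1\}$ has probability bounded away from zero \cite{Janson}. Conditionally on this event, $A_r$ is uniform. For $m=1$ the same holds if loops are also forbidden.

The nonzero eigenvalues of $A_1\cdots A_m$ are those of $d_*Q\Pi^{(1)}$, where
\[
Q=d_*^{-1}S'_1A_2\cdots A_mS_1.
\]
This is a bistochastic matrix of size $N=N_1$, independent of $\Pi^{(1)}$. The graph on the layers $2,\dots,m+1$ has $O_p(1)$ cycles of length at most $4m$. Away from these cycles, each row and column of $Q$ has $d_*$ entries equal to $1/d_*$. So (A) holds with $d=d_*$ and $\rho=d_*^{-1/2}$, with probability $1-o(1)$.

We compute $\Delta_N$ away from the cycles. A vertex of layer $r$, $2\le r\le m+1$, is reached from $a_r=d'_1\cdots d'_{r-1}$ rows of $Q$. Among these, $a_r^2(1-1/d'_{r-1})$ ordered pairs of rows have paths that first meet at this vertex. For each such pair, the corresponding entry of $\rho^{-2}QQ^T$ is $(d_2\cdots d_{r-1})^{-1}=N/(a_rn_r)$. The diagonal entries equal $1$. Hence
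\[
\Delta_N=\sum_{r=2}^{m+1}\frac1{n_r}\Big(1-\frac1{d'_{r-1}}\Big)+O_p(N^{-2})=\sum_{r=1}^m\Big(\frac1{n_r}-\frac1{N_r}\Big)+O_p(N^{-2}).
\]
The last sum is $\widehat\Delta_n$, and the error does not affect the normalization. Applying Theorem~\ref{t1} conditionally on $A_2,\dots,A_m$ proves the result when $A_1$ follows the configuration model.

Finally, let $\mathcal S$ be the event that $A_1$ has no multiple edges and, for the corollary, no loops. Only $O_p(1)$ pairs take part in loops or multiple edges. With probability $1-o(1)$ all of them are revealed by time $K_0$. So, for every $p$, $\mathcal S$ differs from an event in $\mathcal F$ by a set of probability $o(1)$. By \eqref{cond},
\[
\PP(\mathcal N=2k,\ \mathcal S)-\PP(Z_y=k)\PP(\mathcal S)\to0.
\]
Dividing by $\PP(\mathcal S)$ completes both proofs.\done

\end{document}
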